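\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{problem*}{Problem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Span}{Span}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step $#1$}\ }

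\begin{document}
\title[$h$-Principle and Controllability]{The $h$-Principle for Maps Transverse to Controllable Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that maps transverse to a smooth distribution $\cD$ on a connected manifold satisfy the relative parametric $h$-principle if and only if any two points are joined by a $\cD$-horizontal path, and that the $C^0$-dense version holds if and only if the same is true in every connected open subset. In particular, both hold for every smooth bracket-generating distribution, which settles a question of M.~Gromov in full.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $\cD$ is a \emph{distribution}, that is, a smooth field of tangent $n$-planes, on a connected manifold $M$ of dimension $N=n+p$, with $n,p\ge1$. We write $\lambda:TM\to TM/\cD$ for the quotient map. A curve is \emph{horizontal} if its velocity lies in $\cD$. One calls $\cD$ \emph{bracket-generating} if its local sections, together with their iterated Lie brackets, span every tangent space of $M$. By the Chow--Rashevskii theorem, such a $\cD$ is \emph{controllable}: any two points are joined by a piecewise smooth horizontal curve. It is even \emph{locally controllable}, by which we mean controllable in each connected open subset of $M$.

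Let $\Sigma$ be a manifold of dimension $m$. We say that $u:\Sigma\to M$ is \emph{transverse} to $\cD$ if $\lambda\circ du$ has rank $\min(m,p)$ everywhere. For $m<p$, such maps satisfy the $h$-principle whatever $\cD$ is \cite[p.~87]{Gro86}. For $m\ge p$ they need not: no circle in $\R^3$ is transverse to the foliation by parallel planes. Gromov left the following as an exercise in \cite[p.~84]{Gro86}.

\begin{problem*}
Show that maps transverse to a bracket-generating distribution satisfy the $h$-principle.
\end{problem*}

His hint relies on the microflexibility of horizontal curves, which fails because of the rigid curves of Bryant and Hsu \cite{BH}; see also \cite[p.~254]{Gro96}. Eliashberg and Mishachev treated contact structures \cite[Section~14.2]{EM} and proposed to repair the general argument by restricting to a microflexible class of curves. This was done by del Pino and Presas for Engel structures \cite{PP}, by del Pino and Shin for real analytic bracket-generating distributions \cite{PS}, and by Bhowmick for smooth ones of constant growth \cite{Bho}. Mart\'inez-Aguinaga and del Pino gave a different proof for transverse curves, which covers embedded curves when $N\ge4$, again assuming constant growth \cite{MP}. To our knowledge, the problem has remained open for general smooth distributions.

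In this article we solve it, and we determine exactly which distributions have the property. The word \emph{complete} below means parametric and relative (Definition~\ref{defn:hPrin}).

\begin{theorem*}
Let $\cD$ be a smooth distribution on a connected manifold $M$.
\begin{enumerate}
\item Maps transverse to $\cD$ satisfy the complete $h$-principle, for every source manifold, if and only if $\cD$ is controllable.
\item They satisfy the complete $C^0$-dense $h$-principle, for every source manifold, if and only if $\cD$ is locally controllable.
\end{enumerate}
Both statements hold also for transverse immersions of manifolds of dimension less than $\dim M$.
\end{theorem*}

The precise statements are Theorems~\ref{thm:trans} and~\ref{thm:imm}. They show that when the hypothesis fails, the $h$-principle fails in every dimension $m\ge p$ under consideration. No condition on Lie brackets appears, and in (1) the distribution may be integrable on large open sets. In the locally controllable case we prove more, namely that $\lambda\circ du$ can be prescribed up to an arbitrarily small error (Theorem~\ref{thm:approx}).

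The proof uses neither microflexibility nor the Nash--Gromov implicit function theorem. Instead of curves that are regular on every subinterval, it needs just one curve from each point at which the endpoint map is a submersion. Such a curve yields a horizontal contraction of a neighborhood of its initial point, which we call a \emph{funnel}. We show that any open first order relation with funnels satisfies the $h$-principle (Theorem~\ref{thm:funnel}). Several ingredients are borrowed. The observation that sliding a map along a horizontal direction does not affect $\lambda\circ du$ is the basis of Gromov's hint. We treat one coordinate at a time and interpolate between thin slabs, as in convex integration and holonomic approximation \cite{Gro86,EM}. Absorbing an error along an inserted regular curve is the idea behind Coron's return method \cite{Cor} and the controllers of \cite{MP}.

Section~\ref{sec:controllable} collects the facts we need about controllability. In Section~\ref{sec:funnels} we construct the horizontal contractions and prove the $h$-principle for relations with funnels. Section~\ref{sec:trans} contains the main theorems.

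\section{Controllable Distributions}\label{sec:controllable}
All manifolds are second countable, and all maps are smooth unless stated otherwise. We fix a Riemannian metric on $M$. Let $\Gamma_c\cD$ be the space of compactly supported sections of $\cD$, and let $\mathcal G$ be the group generated by their flows $e^{tX}$. An \emph{orbit} of $\cD$ is an orbit of $\mathcal G$. We use the orbit theorem of Sussmann and Stefan in the following form.

\begin{theorem}[{\cite{Sus,Ste}; see also \cite[Section~3]{KMS}}]\label{thm:orbit}
Each orbit $O$ is a connected immersed submanifold of $M$, and
\[T_yO=\Span\{(g_*X)(y)\mid g\in\mathcal G,\ X\in\Gamma_c\cD\}\supset\cD_y,\qquad y\in O.\]
If $O$ has codimension $r$, then each point of $O$ is the center of a chart $(y',y''):U\to\R^{N-r}\times\R^r$ such that $O\cap U=\{y''\in T\}$ for a countable set $T\subset\R^r$.
\end{theorem}

Locally, a horizontal curve solves an equation $\dot y=\sum c_i(s)X_i(y)$ with $X_i\in\Gamma_c\cD$. The fields $X_i$ are tangent to the orbits, so the curve stays in one orbit. As $M$ is connected, it follows that $\cD$ is controllable if and only if every orbit has codimension zero.

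\begin{defn}
A nonempty embedded submanifold $S\subset M$, not necessarily closed, is \emph{invariant} if $\cD_y\subset T_yS$ for all $y\in S$.
\end{defn}

\begin{prop}\label{prop:invariant}
The distribution $\cD$ is locally controllable if and only if it has no invariant submanifold of positive codimension. This is the case if $\cD$ is bracket-generating.
\end{prop}
\begin{proof}
Given such a submanifold $S$, choose a connected open set $U$ in which $S\cap U$ is closed and nonempty. Horizontal curves in $U$ cannot leave $S$, so $\cD|_U$ is not controllable. Conversely, if $U$ is connected and $\cD|_U$ is not controllable, then $\cD|_U$ has an orbit of positive codimension, and a small piece of this orbit is invariant. The last claim holds because brackets of vector fields tangent to $S$ are tangent to $S$.
\end{proof}

\begin{example}
For a function $\varphi:\R\to\R$, let $\cD_\varphi=\ker(dx_3-\varphi(x_2)\,dx_1)$ on $\R^3$. It is spanned by $\partial_2$ and $\partial_1+\varphi(x_2)\partial_3$, whose iterated brackets are spanned by the fields $\varphi^{(k)}(x_2)\partial_3$, $k\ge1$. The distribution $\cD_\varphi$ is
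\begin{itemize}
\item bracket-generating of constant growth if and only if $\varphi'$ has no zeros;
\item bracket-generating if and only if $\varphi'$ has no zeros of infinite order;
\item locally controllable if and only if $\varphi$ is constant on no interval;
\item controllable if and only if $\varphi$ is not constant.
\end{itemize}
For the third claim, note that an invariant surface contains a segment parallel to $\partial_2$, and that $\varphi'$ vanishes on it. For the fourth, lift rectangles in the $(x_1,x_2)$-plane. Thus each of these four classes is strictly larger than the previous one.
\end{example}

Controllability will enter the construction through the next lemma. Its second half is Krener's maximal rank argument \cite{Kre}.

\begin{lemma}\label{lemma:flows}
Let $\cD$ be controllable and $y\in M$. Then there are $X_1,\dots,X_k\in\Gamma_c\cD$ such that the map
\[E:\R^k\to M,\qquad E(t)=e^{t_kX_k}\circ\dots\circ e^{t_1X_1}(y),\]
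is a submersion at some point $t^0$. If $\cD$ is locally controllable and $\ell>0$, we may also require $|X_i|\le1$ and $\sum|t^0_i|<\ell$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:orbit}, there are $g_i\in\mathcal G$ and $X_i'\in\Gamma_c\cD$ such that the vectors $(g_{i*}X'_i)(y)$, $1\le i\le N$, form a basis of $T_yM$. Apply the diffeomorphisms $g_ie^{t_iX_i'}g_i^{-1}$ successively to $y$. The result is a submersion in $(t_1,\dots,t_N)$ at the origin. Writing each $g_i^{\pm1}$ as a product of flows and letting all the times vary, we obtain $E$.

For the second claim, consider all maps $E$ with $|X_i|\le1$, restricted to $\{\sum|t_i|<\ell\}$. Choose $E$ and $t^0$ for which the rank $r$ of $dE_{t^0}$ is maximal. The rank is constant near $t^0$, so $E$ maps a small neighborhood of $t^0$ onto a submanifold $S$ of dimension $r$. For $X\in\Gamma_c\cD$ with $|X|\le1$, the map $(t,t')\mapsto e^{t'X}E(t)$ has rank at most $r$ at $(t,0)$. Hence $X$ is tangent to $S$. So $S$ is invariant, and $r=N$ by Proposition~\ref{prop:invariant}.
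\end{proof}

\section{Regular Horizontal Curves and Funnels}\label{sec:funnels}

\subsection{Regular Horizontal Curves}
Let $\gamma:[0,1]\to M$ be a horizontal curve with $\gamma(0)=y_0$. A \emph{variation field} along $\gamma$ is a field $Y=\partial_t\gamma_t|_{t=0}$, where $\gamma_t$ is a smooth family of horizontal curves with $\gamma_0=\gamma$. The following notion is standard \cite{Hsu}.

\begin{defn}
The curve $\gamma$ is \emph{regular} if every vector of $T_{\gamma(1)}M$ is the value $Y(1)$ of a variation field with $Y(0)=0$.
\end{defn}

To describe the variation fields, trivialize $\gamma^*\cD$ and extend. This gives sections $X_1(s,\cdot),\dots,X_n(s,\cdot)$ of $\cD$, smooth in $s$ and supported in a fixed compact set, which form a frame of $\cD$ near the graph of $\gamma$ in $[0,1]\times M$. For $y\in M$ and a smooth \emph{control} $c:[0,1]\to\R^n$, let $\gamma_{y,c}$ be the horizontal curve that starts at $y$ and solves
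\[\dot\gamma_{y,c}(s)=\sum_ic_i(s)X_i\big(s,\gamma_{y,c}(s)\big).\]
Then $\gamma=\gamma_{y_0,c^0}$ for a unique control $c^0$. Any smooth family of horizontal curves through $\gamma$ has this form for small values of its parameter. Let $\Phi_s:T_{y_0}M\to T_{\gamma(s)}M$ be the differential of $y\mapsto\gamma_{y,c^0}(s)$. By variation of constants, the derivative of $\gamma_{y,c}$ at $(y_0,c^0)$ in the direction $(v,e)$ is
\begin{equation}\label{eqn:variation}
Y(s)=\Phi_s\Big(v+\int_0^s\Phi_t^{-1}\sum_ie_i(t)X_i\big(t,\gamma(t)\big)\,dt\Big).
\end{equation}
So a field $Y$ along $\gamma$ is a variation field if and only if
\[\nabla Y\coloneqq\Phi_s\tfrac{d}{ds}\big(\Phi_s^{-1}Y\big)\in\cD.\]

\begin{lemma}\label{lemma:variation}
Fix a splitting $\gamma^*TM=\gamma^*\cD\oplus V$, and write $Y=Y^{\cD}+Y^V$ accordingly. For each section $\kappa$ of $\gamma^*\cD$ and each $v\in V_0$, there is a unique variation field with $Y^{\cD}=\kappa$ and $Y^V(0)=v$. It depends linearly on $(\kappa,v)$. If $\kappa=0$ and $v\ne0$, then $Y^V$ vanishes nowhere.
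\end{lemma}
\begin{proof}
The condition on $Y$ reads $\lambda(\nabla Y^V)=-\lambda(\nabla\kappa)$. Since $\lambda|_V$ is an isomorphism, this is a linear first order ordinary differential equation for $Y^V$. It is homogeneous when $\kappa=0$.
\end{proof}

\begin{lemma}\label{lemma:regular}
Let $y_0\in M$.
\begin{enumerate}
\item If $\cD$ is controllable and $0\ne v\in\cD_{y_0}$, there is an immersed regular horizontal curve with $\gamma(0)=y_0$ and $\dot\gamma(0)=v$.
\item If $\cD$ is locally controllable, there are regular horizontal curves of arbitrarily small length starting at $y_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $E$ and $t^0$ from Lemma~\ref{lemma:flows}. Let $\gamma_t$ start at $y_0$ and follow the flow of the $i$-th field for time $t_i$, successively for $i=1,\dots,k$. We parametrize it monotonically on each piece, and so that it is stationary near the junctions. Then $\gamma_t$ is a smooth family of smooth horizontal curves with $\gamma_t(1)=E(t)$. Hence $\gamma=\gamma_{t^0}$ is regular, and (2) follows.

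For (1), write $\gamma=\gamma_{y_0,c^0}$ as above. Choose $N$ control variations $e$ for which the vectors $Y(1)$ in \eqref{eqn:variation}, with $Y(0)=0$, form a basis. By Gr\"onwall's inequality, the curve $\gamma_{y_0,c}$ and the associated maps $\Phi_s$ depend continuously, uniformly in $s$, on $c$ in the $L^1$-norm. So if $c$ is $L^1$-close to $c^0$, then $\gamma_{y_0,c}$ is regular, and the $X_i$ form a frame along it. Now $n\ge2$, since line fields are integrable and $p\ge1$. We can therefore make $c^0$ nowhere zero by adding a small constant, and then alter it on a short initial interval, within $\R^n\setminus\{0\}$, so that the initial velocity is $v$. The resulting curve proves (1).
\end{proof}

A regular curve can be thickened to a horizontal contraction with prescribed derivative.

\begin{prop}\label{prop:contraction}
Let $\gamma$ be a regular horizontal curve starting at $y_0$, and let $\sigma_0\in\Sigma$. Let $Y(s):T_{\sigma_0}\Sigma\to T_{\gamma(s)}M$ be linear maps such that $s\mapsto Y(s)\zeta$ is a variation field for each $\zeta$. Then there are open neighborhoods $W$ of $\sigma_0$ and $U$ of $y_0$, and a map $\Psi:W\times U\times[0,1]\to M$, such that:
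\begin{enumerate}
\item $\Psi(\sigma,y,0)=y$, and $\Psi(\sigma,y,1)$ is independent of $y$;
\item each curve $\Psi(\sigma,y,\cdot)$ is horizontal, and $\Psi(\sigma_0,y_0,\cdot)=\gamma$;
\item $\partial_\sigma\Psi+\partial_y\Psi\circ Y(0)=Y(s)$ at $(\sigma_0,y_0,s)$, for all $s$.
\end{enumerate}
\end{prop}
\begin{proof}
Take coordinates $\sigma^j$ centered at $\sigma_0$, and a map $u$ defined near $0$ with $u(0)=y_0$ and $du_0=Y(0)$. Let $e^j$ be the control variation that produces $Y(s)\partial_j$ in \eqref{eqn:variation}. By regularity, there are control variations $\hat e^1,\dots,\hat e^N$ which, with $v=0$, produce fields whose values at $s=1$ form a basis. For $\mu\in\R^N$ put
\[c(\sigma,\mu)=c^0+\sum_j\sigma^je^j+\sum_\nu\mu_\nu\hat e^\nu.\]
By the implicit function theorem, the equation
\[\gamma_{y,c(\sigma,\mu)}(1)=\gamma_{u(\sigma),c(\sigma,0)}(1)\]
has a unique small solution $\mu=\mu(\sigma,y)$ for $(\sigma,y)$ near $(0,y_0)$, and this solution is smooth. Uniqueness gives $\mu(\sigma,u(\sigma))=0$. Define $\Psi(\sigma,y,s)=\gamma_{y,c(\sigma,\mu(\sigma,y))}(s)$. Then (1) and (2) hold. Differentiating the identity $\Psi(\sigma,u(\sigma),s)=\gamma_{u(\sigma),c(\sigma,0)}(s)$ at $\sigma=0$ gives (3).
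\end{proof}

\subsection{The $h$-Principle for Relations with Funnels}
The distribution plays no role in this subsection. Let $\Sigma$ be an $m$-manifold without boundary, let $P$ be a manifold of parameters, possibly with boundary, and put $Z=P\times\Sigma$. We write the points of $P\times J^1(\Sigma,M)$ as $(z,y,L)$, where $z=(a,\sigma)\in Z$, $y\in M$ and $L:T_\sigma\Sigma\to T_yM$ is linear. For a map defined on $Z$, the symbol $d$ denotes the differential along $\Sigma$.

A \emph{formal solution} of a subset $\cR\subset P\times J^1(\Sigma,M)$ is a smooth section $\xi=(f,F):Z\to\cR$. It is \emph{holonomic} where $F=df$. Homotopies are smooth, and we reparametrize them to be stationary near their ends before concatenating.

\begin{defn}\label{defn:hPrin}
We say that $\cR$ \emph{satisfies the $h$-principle} if, for every closed set $A\subset Z$, each formal solution that is holonomic near $A$ can be joined to a holonomic one by a homotopy $(f_t,F_t)$ of formal solutions that is fixed near $A$. The $h$-principle is \emph{$C^0$-dense} if, given a continuous function $\varepsilon>0$ on $Z$, one can also arrange $\dist(f_t(z),f_0(z))<\varepsilon(z)$. A relation $\cR_0\subset J^1(\Sigma,M)$ satisfies the \emph{complete} ($C^0$-dense) $h$-principle if $P\times\cR_0$ satisfies the ($C^0$-dense) $h$-principle for every $P$.
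\end{defn}

This includes the versions relative to the domain and relative to the parameter. For open $\cR_0$ it implies, by the usual smoothing of families, that the space of solutions is weakly homotopy equivalent to the space of formal solutions.

\begin{defn}\label{defn:funnel}
Let $\cR\subset P\times J^1(\Sigma,M)$ be open. A \emph{funnel} at a point $\eta_0\in\cR$ consists of open sets $W\subset\Sigma$ and $U\subset M$, an open neighborhood $\cN\subset\cR$ of $\eta_0$ lying over $W\times U$, and a map $\Psi:W\times U\times[0,1]\to M$, with the following properties.
\begin{enumerate}
\item[(F1)] $\Psi(\sigma,y,0)=y$, and $\Psi(\sigma,y,1)$ is independent of $y$.
\item[(F2)] For all $\eta=(z,y,L)\in\cN$, $s\in[0,1]$ and $\alpha\in T^*_\sigma\Sigma$, the jet
\[\Psi_*(\eta,s,\alpha)\coloneqq\big(z,\ \Psi,\ \partial_\sigma\Psi+\partial_y\Psi\circ L+\alpha\otimes\partial_s\Psi\big)\]
lies in $\cR$. Here $\Psi$ and its derivatives are evaluated at $(\sigma,y,s)$.
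\end{enumerate}
\end{defn}

It follows from (F1) that
\begin{equation}\label{eqn:ends}
\Psi_*(\eta,0,0)=\eta,\qquad\text{and}\qquad\Psi_*(\eta,1,0)\text{ depends only on }z.
\end{equation}
Moreover, let $(g,G)$ be a local section with values in $\cN$, let $s$ be a function of $z$ with values in $[0,1]$, and put $(\tilde g,\tilde G)=\Psi_*\big((g,G),s,ds\big)$. The chain rule gives
\begin{equation}\label{eqn:defect}
\tilde G-d\tilde g=\partial_y\Psi\circ(G-dg).
\end{equation}

\begin{theorem}\label{thm:funnel}
An open set $\cR\subset P\times J^1(\Sigma,M)$ that has a funnel at each of its points satisfies the $h$-principle.
\end{theorem}

No invariance under diffeomorphisms is assumed, and $\Sigma$ may be closed. The theorem rests on the next lemma, which makes one more partial derivative holonomic.

\begin{lemma}\label{lemma:oneDirection}
Let $\cR$ be as in Theorem~\ref{thm:funnel}, let $A\subset Z$ be closed, and let $1\le k\le m$. Let $\Omega\subset Z$ be an open set lying over a chart $(\sigma^1,\dots,\sigma^m)$ of $\Sigma$, and let $C\subset\Omega$ be compact. Suppose that $\xi=(f,F)$ is a formal solution over $\Omega$, holonomic near $A\cap\Omega$, such that $F\partial_j=\partial_jf$ for $j<k$. Then, over some open neighborhood $\Omega'$ of $C$, there is a homotopy of formal solutions, fixed near $A$, from $\xi$ to some $(\tilde f,\tilde F)$ with $\tilde F\partial_j=\partial_j\tilde f$ for $j\le k$.
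\end{lemma}
\begin{proof}
We add to $f$ a small sawtooth with the required slope. The new map jumps across finitely many walls, and we hide each jump at the end of a funnel.

\step{1} \emph{Choosing the funnels.} Let $\Omega'$ be an open neighborhood of $C$ with compact closure in $\Omega$. Put
\[v=F\partial_k-\partial_kf,\qquad K=\supp v\cap\overline{\Omega'}.\]
The set $K$ is compact and disjoint from $A$, and we may assume that it is nonempty. Cover it by open sets $\Omega_1,\dots,\Omega_l$ with compact closures in $\Omega\setminus A$, so small that $\xi(\overline{\Omega_i})\subset\cN_i$ for some funnels $(\Psi_i,\cN_i)$. Choose functions $\rho_i,\chi_i:Z\to[0,1]$, supported in $\Omega_i$, such that $\sum\rho_i=1$ on $K$ and $\chi_i=1$ near $\supp\rho_i$. None of these choices depends on the small number $\delta>0$ used below.

\step{2} \emph{The sawtooth.} For $1\le i\le l$, let $b_i:\R\to\R$ be the $l\delta$-periodic function equal to $x-i\delta$ on $[i\delta,(i+l)\delta)$. For $q\in\mathbb Z$, let $i(q)\in\{1,\dots,l\}$ be congruent to $q$ modulo $l$. On $\Omega$, define
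\[b=\sum_i\rho_i\,b_i(\sigma^k),\qquad H=\bigcup_q\big(\{\sigma^k=q\delta\}\cap\supp\rho_{i(q)}\big).\]
The set $H$ is closed, and $b$ is smooth off $H$. Embed $M$ in a Euclidean space, and let $\pi$ be a smooth retraction of a neighborhood onto $M$. We have $|b_i|\le l\delta$, $b_i'=1$ away from the jumps, and $(\sum\rho_i)v=v$ on $\Omega'$. Therefore, uniformly on $\Omega'\setminus H$,
\[bv=O(\delta),\qquad \Delta\coloneqq\sum_{j\le k}\partial_j(bv)\,d\sigma^j-v\,d\sigma^k=O(\delta).\]
For $t\in[0,1]$, define a section $\eta_t=(g_t,G_t)$ over $\Omega'\setminus H$ by
\[g_t=\pi(f+tbv),\qquad G_t=d\pi_{f+tbv}\circ(F+t\Delta).\]
It is smooth in $(z,t)$, and it equals $\xi$ for $t=0$ and outside $K$. For $j\le k$ we have $(F+\Delta)\partial_j=\partial_j(f+bv)$, so that
\begin{equation}\label{eqn:holonomic}
G_1\partial_j=\partial_jg_1\qquad\text{for }j\le k.
\end{equation}
Finally, $\eta_t$ is uniformly $O(\delta)$-close to $\xi$. Since $\overline{\Omega'}$ and the $\overline{\Omega_i}$ are compact, we can fix $\delta$ so small that, for all $t$, the section $\eta_t$ takes values in $\cR$, and takes values in $\cN_i$ at the points of $\Omega_i$.

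\step{3} \emph{Hiding the jumps.} Let $\beta:\R\to[0,1]$ be supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$. The functions
\[s_q(z)=\chi_{i(q)}(z)\,\beta(\sigma^k/\delta-q),\qquad q\in\mathbb Z,\]
have disjoint supports, and only finitely many of them are nonzero. Each point of $H$ has a neighborhood on which some $s_q$ is identically $1$. Let $\eta$ be either $\xi$ or one of the $\eta_t$. For $\tau\in[0,1]$, define
\[\cT_\tau\eta(z)=\begin{cases}(\Psi_{i(q)})_*\big(\eta(z),\tau s_q(z),\tau\,ds_q(z)\big),&z\in\Omega_{i(q)},\ |\sigma^k/\delta-q|<\frac12,\\[2pt] \eta(z),&z\notin\bigcup_q\supp s_q.\end{cases}\]
The two cases describe open sets that cover $\Omega$, and the formulas agree on the overlap by \eqref{eqn:ends}. So $\cT_\tau\eta$ is smooth where $\eta$ is defined, and it takes values in $\cR$ by (F2).

The family $\cT_\tau\xi$ is a homotopy of formal solutions over $\Omega'$ from $\xi$ to $\cT_1\xi$. Next consider the family $\cT_1\eta_t$, which is defined over $\Omega'\setminus H$ and starts at $\cT_1\xi$. By \eqref{eqn:ends}, it coincides with $\cT_1\xi$ near each point of $H$, for every $t$. It therefore extends to a smooth homotopy of formal solutions over all of $\Omega'$. Let $(\tilde f,\tilde F)=\cT_1\eta_1$ be its endpoint. By \eqref{eqn:defect} and \eqref{eqn:holonomic}, we have $\tilde F\partial_j=\partial_j\tilde f$ for $j\le k$ off $H$. As $H$ is nowhere dense, this holds everywhere on $\Omega'$. Both homotopies are fixed outside the compact set $\bigcup\overline{\Omega_i}$, which is disjoint from $A$.
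\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:funnel}]
Cover $Z$ by compact sets $C_1,C_2,\dots$ with $C_\nu\subset\Omega^\nu$, where the $\Omega^\nu$ form a locally finite family of open sets, each lying over a chart of $\Sigma$. Put $A_0=A$ and $A_\nu=A_{\nu-1}\cup C_\nu$. Suppose that $\xi$ is a formal solution, holonomic near $A_{\nu-1}$. Apply Lemma~\ref{lemma:oneDirection} successively for $k=1,\dots,m$, with $C=C_\nu$ and with $A_{\nu-1}$ in place of $A$. We obtain a homotopy $\xi_t$ over an open neighborhood $\Omega'\subset\Omega^\nu$ of $C_\nu$, fixed near $A_{\nu-1}$, with $\xi_1$ holonomic. Let $\chi:Z\to[0,1]$ be compactly supported in $\Omega'$ and equal to $1$ near $C_\nu$. Then $z\mapsto\xi_{t\chi(z)}(z)$ extends to a homotopy of formal solutions over $Z$, fixed near $A_{\nu-1}$ and outside $\Omega^\nu$. Its endpoint is holonomic near $A_\nu$.

Locally on $Z$, only finitely many of these homotopies are nonconstant. Their concatenation is thus a smooth homotopy, fixed near $A$, and it ends at a holonomic section.
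\end{proof}

\subsection{A Toy Case}
Consider immersions $\R^m\to\R^N$ with $m<N$. Given a jet $(0,y_0,L_0)$ with $L_0$ injective, pick $e\notin\im L_0$ and put
\[\Psi(\sigma,y,s)=(1-s)y+s(y_0+L_0\sigma+e).\]
The linear map in (F2) is
\[(1-s)L+sL_0+\alpha\otimes(e+y_0-y+L_0\sigma).\]
It is injective for all $s$ and $\alpha$ when $(\sigma,y,L)$ is close to $(0,y_0,L_0)$. So $\Psi$ is a funnel, and Theorem~\ref{thm:funnel} recovers Hirsch's theorem \cite{Hir}. For transverse maps, we replace the segment $y_0+se$ by a regular horizontal curve. The term containing $\alpha$ then disappears modulo $\cD$.

\section{The $h$-Principle for Transverse Maps}\label{sec:trans}
Let $\cR_{\mathrm{tran}}\subset J^1(\Sigma,M)$ be the open set of jets $(\sigma,y,L)$ for which $\lambda\circ L$ has rank $\min(m,p)$.

\begin{theorem}\label{thm:trans}
For a distribution $\cD$ of corank $p$ on a connected manifold $M$, the following are equivalent.
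\begin{enumerate}
\item[(a)] $\cD$ is controllable.
\item[(b)] For every $\Sigma$, maps $\Sigma\to M$ transverse to $\cD$ satisfy the complete $h$-principle.
\item[(c)] For some $m\ge p$, maps $\R^m\to M$ transverse to $\cD$ satisfy the $h$-principle whenever $P$ is a closed disc of dimension at most $2$ and $A=(\partial P\times\R^m)\cup(P\times A')$, with $A'\subset\R^m$ closed.
\end{enumerate}
They remain equivalent if we require local controllability in \textup{(a)} and $C^0$-density in \textup{(b)} and \textup{(c)}.
\end{theorem}

Combining this with Proposition~\ref{prop:invariant} solves Gromov's problem.

\begin{corr}
Maps transverse to a smooth bracket-generating distribution satisfy the complete $C^0$-dense $h$-principle. In particular, for $\dim\Sigma\ge p$, a map $f:\Sigma\to M$ can be $C^0$-approximated by transverse maps whenever there is an epimorphism $T\Sigma\to f^*(TM/\cD)$.
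\end{corr}

Clearly (b) implies (c). We prove that (c) implies (a) in Section~\ref{sec:necessity}.

\begin{proof}[Proof of Theorem~\ref{thm:trans}, \textup{(a)} implies \textup{(b)}]
Let $(f,F)$ be a formal solution over $Z=P\times\Sigma$. In the $C^0$-dense case let $\varepsilon$ be the given function, and otherwise put $\varepsilon=\infty$. The set
\begin{equation}\label{eqn:relation}
\cR=\{(z,y,L)\in P\times\cR_{\mathrm{tran}}\mid\dist(y,f(z))<\varepsilon(z)\}
\end{equation}
is open, and $(f,F)$ is a formal solution of it. By Theorem~\ref{thm:funnel}, it suffices to construct a funnel at each point $\eta_0=(z_0,y_0,L_0)$ of $\cR$. Write $z_0=(a_0,\sigma_0)$.

The set $U_0=\{y\mid\dist(y,f(z_0))<\varepsilon(z_0)\}$ is open and connected, and in either case $\cD|_{U_0}$ is controllable. Lemma~\ref{lemma:regular} gives a regular horizontal curve $\gamma$ in $U_0$ starting at $y_0$. Split
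\[T_{\sigma_0}\Sigma=K\oplus K',\qquad K=\ker(\lambda\circ L_0),\qquad\dim K'=\min(m,p).\]
Since $L_0(K')\cap\cD_{y_0}=0$, we can choose a splitting $\gamma^*TM=\gamma^*\cD\oplus V$ with $L_0(K')\subset V_0$. Choose also a smooth family of linear maps $\kappa(s):K\to\cD_{\gamma(s)}$ with $\kappa(0)=L_0|_K$. By Lemma~\ref{lemma:variation}, there is a family of linear maps $Y(s):T_{\sigma_0}\Sigma\to T_{\gamma(s)}M$, consisting of variation fields, such that
\begin{equation}\label{eqn:Y}
Y(0)=L_0,\qquad Y^{\cD}(s)|_K=\kappa(s),\qquad Y^{\cD}(s)|_{K'}=0.
\end{equation}
By the last assertion of that lemma, $\lambda\circ Y(s)$ is injective on $K'$. Hence it has rank $\min(m,p)$ for all $s$.

Let $\Psi$ be given by Proposition~\ref{prop:contraction}. It satisfies (F1). Since $\partial_s\Psi\in\cD$, we have
\begin{equation}\label{eqn:modD}
\lambda\circ(\partial_\sigma\Psi+\partial_y\Psi\circ L+\alpha\otimes\partial_s\Psi)=\lambda\circ(\partial_\sigma\Psi+\partial_y\Psi\circ L),
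\end{equation}
which does not involve $\alpha$. At $\eta=\eta_0$ this map is $\lambda\circ Y(s)$, and its base point $\gamma(s)$ lies in $U_0$. The conditions defining $\cR$ are open and $[0,1]$ is compact, so (F2) holds for all $\eta$ in a neighborhood of $\eta_0$.
\end{proof}

\subsection{Immersions Transverse to a Distribution}

\begin{theorem}\label{thm:imm}
Theorem~\ref{thm:trans} remains true for immersions transverse to $\cD$, provided that $\dim\Sigma<\dim M$ in \textup{(b)} and $p\le m<\dim M$ in \textup{(c)}. In particular, transverse immersions of positive codimension satisfy the complete $C^0$-dense $h$-principle for every smooth bracket-generating distribution.
\end{theorem}
\begin{proof}
Again (b) implies (c), and Section~\ref{sec:necessity} shows that (c) implies (a). To see that (a) implies (b), add to \eqref{eqn:relation} the condition that $L$ be injective. We repeat the preceding proof, choosing $\gamma$ and $\kappa$ with more care.

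The space $\im L_0\cap\cD_{y_0}=L_0(K)$ has dimension $\max(m-p,0)<n$. By Lemma~\ref{lemma:regular}, we can take $\gamma$ to be immersed, with $\dot\gamma(0)\notin L_0(K)$. Then $\gamma^*\cD/\langle\dot\gamma\rangle$ is a vector bundle over $[0,1]$, hence trivial, and $L_0$ maps $K$ injectively to its fiber over $0$. So we can choose $\kappa(s)$ to induce an injection $K\to\cD_{\gamma(s)}/\langle\dot\gamma(s)\rangle$ for all $s$.

Suppose that $Y(s)(\zeta+\zeta')+t\dot\gamma(s)=0$, with $\zeta\in K$, $\zeta'\in K'$ and $t\in\R$. By \eqref{eqn:Y}, the $\cD$-component of this equation is $\kappa(s)\zeta+t\dot\gamma(s)=0$. So $\zeta=0$ and $t=0$, and then $\zeta'=0$ because $Y(s)$ is injective on $K'$. This shows that the linear map
\[T_\sigma\Sigma\oplus\R\to T_{\Psi(\sigma,y,s)}M,\qquad(\zeta,t)\mapsto(\partial_\sigma\Psi+\partial_y\Psi\circ L)\zeta+t\,\partial_s\Psi,\]
is injective for $\eta=\eta_0$ and all $s$. It remains injective for all $s$ when $\eta$ is near $\eta_0$. The linear map in (F2) is its composition with $\zeta\mapsto(\zeta,\alpha(\zeta))$, and is therefore injective for every $\alpha$. Thus $\Psi$ is a funnel for the smaller relation as well.
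\end{proof}

\subsection{Necessity of Controllability}\label{sec:necessity}
We now prove that (c) implies (a) in Theorems~\ref{thm:trans} and~\ref{thm:imm}. A \emph{solution} will mean a transverse map in the first case and a transverse immersion in the second. The point is that the preimage of an orbit has no monodromy around a contractible loop of solutions, while the $h$-principle would allow us to create some.

\begin{proof}
Assume (c), and suppose that $\cD$ has an orbit $O$ of codimension $r\ge1$. Take $y_0\in O$, and let $(y',y''):U\to\R^{N-r}\times\R^r$ be a chart centered at $y_0$ as in Theorem~\ref{thm:orbit}. There is a solution $w:\R^m\to U$ with $w(0)=y_0$: choose a suitable $1$-jet, and reparametrize a small piece of a map that represents it. Put
\[S=\{\sigma\in\R^m\mid y''(w(\sigma))=0\}.\]
This set is closed and contains $0$. The differential $dy''$ vanishes on $\cD_{y_0}\subset T_{y_0}O$, and $\lambda\circ dw_0$ is onto because $m\ge p$. So $y''\circ w$ is a submersion at $0$, and there is a point $x_*\notin S$. Fix an open ball $B$ containing $0$ and $x_*$. Call a formal solution \emph{admissible} if it equals $j^1w$ outside a compact subset of $B$. In a family, this compact subset is to be independent of the parameter.

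\step{1} \emph{A contractible formal loop.} For each compactly supported map $\tau:B\to\R^m$, extended by zero, the formula
\[\xi[\tau](\sigma)=\big(\sigma,\ w(\sigma-\tau(\sigma)),\ dw_{\sigma-\tau(\sigma)}\big)\]
defines an admissible formal solution. It is holonomic on any open set where $\tau$ is constant. Choose $\tau$ equal to $0$ near $S$ and to $x_*$ near $x_*$. Let $\chi$ be a bump function on $\R^m$ that equals $1$ near $0$, and put
\[\tau_\theta(\sigma)=\tau(\sigma)+\chi(\sigma-\theta x_*)\big(\theta x_*-\tau(\sigma)\big),\qquad\theta\in[0,1].\]
If the support of $\chi$ is small enough, then each $\tau_\theta$ is compactly supported in $B$, and $\tau_0=\tau_1=\tau$. Also $\tau_\theta=\theta x_*$ near $\theta x_*$. The loop $\xi[\tau_\theta]$ is contractible among admissible formal solutions, by linear interpolation between $\tau_\theta$ and $\tau$.

Apply (c) to $\xi[\tau]$, with $P$ a point and $A'=S\cup\{x_*\}\cup(\R^m\setminus B)$. We get a solution $u_0$, equal to $w$ near $S$, and a path from $j^1u_0$ to $\xi[\tau]$ that is fixed near $A'$. Conjugating $\xi[\tau_\theta]$ by this path gives a contractible loop $\xi_t$, $t\in[0,1]$, of admissible formal solutions, based at $j^1u_0$. By construction, there is a path $x(t)$ in $B$ from $0$ to $x_*$ such that, near $x(t)$, the section $\xi_t$ is the $1$-jet of $w(\,\cdot-x(t))$. We parametrize $\xi_t$ and $x(t)$ smoothly, so that they are stationary near $t=0,1$.

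\step{2} \emph{A disc of solutions.} Let $\phi_t$ be an isotopy of $\R^m$, compactly supported in $B$ and stationary near $t=0,1$, with $\phi_t(\sigma)=\sigma+x(t)$ near $0$. Our relation is invariant under diffeomorphisms of $\R^m$, so the pullbacks $\phi_t^*\xi_t$ are formal solutions. They equal $j^1w$ near $A'=\{0\}\cup(\R^m\setminus B)$, and they are holonomic for $t$ near $0$ and $1$. Apply (c) with $P=[0,1]$ and this $A'$, and push the result forward by $\phi_t$. We obtain a loop of solutions $u_t$, based at $u_0$, with
\[u_t(x(t))=y_0\qquad\text{for all }t.\]
The loop $j^1u_t$ is homotopic to $\xi_t$ among admissible formal solutions, so it bounds a disc of them. Apply (c) once more, with $P$ the closed $2$-disc and $A'=\R^m\setminus B$. This gives a map $u:P\times\R^m\to M$ such that each $u(a,\cdot)$ is a solution equal to $w$ outside $B$, and $u(a(t),\cdot)=u_t$. Here $a(t)$ runs once around $\partial P$, starting and ending at a point $a_0$.

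\step{3} \emph{The contradiction.} For $\dot a\in\R^2$, let $\Theta(a,\sigma)\dot a$ be the shortest vector $\zeta\in\R^m$ such that
\[\lambda\big(\partial_au(\dot a)+\partial_\sigma u(\zeta)\big)=0\qquad\text{at }(a,\sigma).\]
Since $\lambda\circ\partial_\sigma u$ is onto, $\Theta$ is smooth, and it vanishes for $\sigma\notin B$. Given $(a,\sigma)$, put $a_s=a+s(a_0-a)$ and solve
\[\dot\sigma_s=\Theta(a_s,\sigma_s)(a_0-a),\qquad s\in[0,1],\]
with initial value $\sigma$. Let $\varrho(a,\sigma)$ be the final value. Then $\varrho$ is continuous and $\varrho(a_0,\sigma)=\sigma$. The curve $s\mapsto u(a_s,\sigma_s)$ is horizontal, so $u(a,\sigma)$ and $u_0(\varrho(a,\sigma))$ lie in the same orbit.

Consequently, $\omega(t)=\varrho(a(t),x(t))$ is a path from $0$ to $x_*$ with $u_0(\omega(t))\in O$ for all $t$. The set of $t$ with $\omega(t)\in S$ is closed and contains $0$. It is also open. Indeed, near such a $t$ we have $u_0\circ\omega=w\circ\omega$, so the continuous function $y''\circ w\circ\omega$ takes values in the countable set $T$, and hence vanishes near $t$. It follows that $x_*\in S$, a contradiction. Thus $\cD$ is controllable.

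Finally, assume the $C^0$-dense form of (c), and let $M'\subset M$ be open and connected. If a formal solution $(f,F)$ has $f(Z)\subset M'$, we can choose $\varepsilon$ so small that the homotopy stays in $M'$. So (c) holds for $(M',\cD|_{M'})$, and $\cD|_{M'}$ is controllable by what we have just proved.
\end{proof}

\begin{remark}
The closing remark of the arXiv version of \cite{Bho} suggests that transverse immersions with $m\ge p$ satisfy the $h$-principle for arbitrary distributions. Theorem~\ref{thm:imm} shows that this cannot hold in the complete form.
\end{remark}

\begin{remark}
The absolute $h$-principle for a single closed manifold does not force controllability. Let $\cD=\ker(dx_3+\varphi(x_3)x_1\,dx_2)$ on $\R^3$, where $\varphi=0$ on $(-\infty,0]$ and $\varphi>0$ on $(0,\infty)$. The plane $x_3=0$ is an orbit, and $\cD$ is contact on $\{x_3>0\}$. Every transverse circle lies in this half-space, as one sees at a minimum of $x_3$. The formal transverse circles in the half-space and in $\R^3$ form homotopy equivalent spaces. Hence the space of transverse circles in $\R^3$ is weakly equivalent to its formal counterpart.
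\end{remark}

\subsection{Prescribing the Differential Modulo a Distribution}
In the locally controllable case, transversality may be replaced by any open condition on $\lambda\circ du$.

\begin{theorem}\label{thm:approx}
Let $\cD$ be locally controllable, for example bracket-generating. Let $Q$ be an open subset of the vector bundle $\hom(T\Sigma,TM/\cD)$ over $\Sigma\times M$. Then the relation $\cR_Q=\{(\sigma,y,L)\mid\lambda\circ L\in Q\}$ satisfies the complete $C^0$-dense $h$-principle.

In particular, suppose that $\cD$ is the common kernel of pointwise independent $1$-forms $\lambda^1,\dots,\lambda^p$. Given a map $f:\Sigma\to M$, $1$-forms $\beta^1,\dots,\beta^p$ on a Riemannian manifold $\Sigma$, and a continuous function $\varepsilon>0$, there is a map $u:\Sigma\to M$ with
\[\dist(u,f)<\varepsilon\qquad\text{and}\qquad|u^*\lambda^\nu-\beta^\nu|<\varepsilon,\quad1\le\nu\le p.\]
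\end{theorem}
\begin{proof}
Define $\cR$ by \eqref{eqn:relation}, with $\cR_Q$ in place of $\cR_{\mathrm{tran}}$, and let $(z_0,y_0,L_0)\in\cR$. Near $y_0$, trivialize $TM/\cD$ and regard $\lambda$ as an $\R^p$-valued $1$-form. By Lemma~\ref{lemma:regular}, there is a regular horizontal curve $\gamma$ starting at $y_0$ whose length $\ell$ is as small as we wish. Let $V$ be the orthogonal complement of $\cD$ along $\gamma$.

For each vector $\zeta$ of a fixed basis of $T_{\sigma_0}\Sigma$, Lemma~\ref{lemma:variation} gives a variation field $Y_\zeta$ with $Y_\zeta(0)=L_0\zeta$ and $|Y_\zeta^{\cD}|$ constant. Evaluating $d\lambda$ on the coordinate fields of a family of horizontal curves gives $\frac{d}{ds}\lambda(Y_\zeta)=d\lambda(\dot\gamma,Y_\zeta)$. Therefore
\[\Big|\frac{d}{ds}\lambda(Y_\zeta)\Big|\le C\,|\dot\gamma|\,\big(|\lambda(Y_\zeta)|+|L_0\zeta|\big),\]
where $C$ depends only on a fixed compact neighborhood of $y_0$ containing $\gamma$. By Gr\"onwall's inequality, the linear maps defined by $Y(s)\zeta=Y_\zeta(s)$ satisfy $\lambda\circ Y(s)=\lambda\circ L_0+O(\ell)$. So, for small $\ell$, we have $(z_0,\gamma(s),Y(s))\in\cR$ for all $s$. Proposition~\ref{prop:contraction} and \eqref{eqn:modD} now give a funnel as before, and Theorem~\ref{thm:funnel} applies.

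For the last assertion, let $Q$ be the set defined by the inequalities $|\lambda^\nu\circ L-\beta^\nu|<\varepsilon$, and start from a formal solution $(f,F)$ with $\lambda^\nu\circ F=\beta^\nu$.
\end{proof}

\begin{remark}
For a single Pfaffian form of constant positive rank, Schikorra \cite{Sch} has recently used corrugations to approximate maps, locally, by H\"older maps that are horizontal in the sense of distributions. Theorem~\ref{thm:approx} is a smooth, approximate counterpart in arbitrary corank, and gives no H\"older estimates. We also note that our construction does not control self-intersections, so it does not extend the results of \cite{MP} on embeddings.
\end{remark}

\end{document}
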